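\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defs}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Well-posedness of planar incompressible flows\\ with arbitrary bounded or slowly growing vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Euler and Navier--Stokes equations in the plane when the vorticity has neither decay nor symmetry. Benedetto, Marchioro and Pulvirenti asked what happens when the vorticity is merely bounded. We answer by describing all solutions whose velocity grows less than quadratically. The solutions with a given datum are in one-to-one correspondence with the continuous paths that the mean velocity and the mean strain near the origin can follow, and every such path produces a global solution. The strain may also be selected by prescribing the harmonic part of the pressure Hessian. The correspondence persists for unbounded vorticities: for all time if $\omega_0=o(\log\log|x|)$, and for a finite time if $\omega_0=O(\log\log|x|)$. This threshold is sharp, since there is a smooth datum of size $\log\log|x|$ whose Euler solution leaves the class in finite time. We also obtain an estimate on the influence of distant vorticity, and the inviscid limit. The uniqueness proof uses a barrier resembling Ibdah's dynamically rescaled moduli for nonlocal drift-diffusion systems, with the scale now descending from spatial infinity.
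\end{abstract}

\section{Introduction}
\subsection{Qualitative summary of the results}
This paper concerns incompressible flow in the whole plane,
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u,\\
\dv u=0,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
with viscosity $\nu\geq0$, when nothing decays at infinity. The vorticity $\omega=\curl u=\partial_1u_2-\partial_2u_1$ solves
\begin{equation}\label{vort}
\partial_t\omega+\dv(u\omega)=\nu\Delta\omega,
\end{equation}
which suggests that a bound on $\|\omega_0\|_{L^\infty}$ should be all that is needed. For $\nu=0$, Yudovich's theorem \cite{Yud} confirms this when $\omega_0$ is also integrable. Benedetto, Marchioro and Pulvirenti \cite{BMP} weakened the integrability assumption and asked what happens without it; the question is recalled in \cite{EJ}.

There are two obstacles. The first is that
\begin{equation}\label{affine}
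u(t,x)=U(t)+S(t)x
\end{equation}
solves \eqref{NS} for every vector $U(t)$ and every trace-free symmetric matrix $S(t)$. These fields have no vorticity, they can start from rest, and they can blow up at any time. The second is that bounded vorticity generates velocities of size $|x|\log|x|$. For example, the field $\nabla^\perp(x_1x_2\log|x|)$ has vorticity $4x_1x_2/|x|^2$. In general there is no limiting strain at infinity, so \eqref{affine} cannot be excluded by asking that limit to vanish.

We measure the velocity and the strain at a fixed finite scale instead, and prove that the four functions of time in \eqref{affine} are the \emph{only} freedom in the problem. For every bounded $\omega_0$, each admissible choice of them gives exactly one global solution. It is not obvious that finitely many conditions near the origin can suffice. The strain rate is unbounded at infinity, so distant errors are amplified at unbounded rates, and the Biot--Savart law transmits them inward instantly.

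Our argument also covers unbounded vorticity. If
\[
\kappa=\limsup_{|x|\to\infty}\frac{|\omega_0(x)|}{\log\log|x|}<\infty,
\]
the same description holds for a time $c/\kappa$, and for all time if $\kappa=0$. We show by an example that the lifespan $c/\kappa$ is optimal up to the constant.

\subsection{Previous work and implications of our results}
Existing theorems for the Euler equations restrict the velocity or impose a symmetry. The paper \cite{BMP} treats $|u_0|\lesssim\jb{x}^\alpha$ with $\alpha<1$ and $\omega_0\in L^q\cap L^\infty$, $\alpha q<2$. Serfati \cite{Ser} treats bounded velocity and vorticity, and Kelliher \cite{Kel} showed that in this class solutions are unique up to an accelerating frame. Cozzi and Kelliher \cite{CK} proved local well-posedness for bounded vorticity and $\alpha<1/2$. Cobb and Koch \cite{CoK} made this global, and left linear growth open. Linear growth is allowed in two settings. Elgindi and Jeong \cite{EJ} proved global well-posedness for bounded vorticity with $m$-fold symmetry, $m\geq3$. Chae and Wolf \cite{CW} proved local well-posedness in a Campanato space of Lipschitz fields, by prescribing the behavior of the pressure. For $\nu>0$, see \cite{GMS} for bounded data and \cite{HS} for perturbations of linear fields.

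Theorem \ref{thm1} below applies to every bounded vorticity, with no symmetry and no further regularity. It contains the existence and uniqueness theorem of \cite{EJ} (Remark \ref{rmksym}), and it extends Kelliher's classification from bounded velocities to all subquadratic ones. One question is not addressed: if $u_0$ happens to grow slowly, we do not decide which of its solutions keep that slow growth. In this respect our theorems complement \cite{CK,CoK}.

The first-breakthrough form of our uniqueness proof follows Ibdah \cite{Ibd}, who built on the moduli of continuity of Kiselev, Nazarov and Volberg \cite{KNV} and their time-dependent version \cite{Kis}. The proof resembles those of \cite{Ibd} in three respects. The nonlocal term is estimated by integrals of a modulus, without any global norm of the velocity. The problem is then reduced to a one-dimensional inequality through a first-breakthrough argument. Finally, a logarithmic loss is absorbed by rescaling a fixed profile in time. There the purpose is to bound gradients of periodic or decaying solutions; here it is to keep disturbances from arriving from infinity.

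Other ingredients are also borrowed. Comparing two flow maps is the classical Lagrangian route to uniqueness \cite{MP}, and it is used with spatial weights in \cite{EJ,CK}. Subtracting Taylor polynomials from a kernel is a standard device, and time-dependent weights appear in \cite{CoK}. Our example uses the hyperbolic flow of Bahouri and Chemin \cite{BC} and Kiselev and \v{S}ver\'ak \cite{KS}, placed at infinity. A finite-time exit from a well-posedness class, for vorticity that is singular at a point, was found in \cite{EMS}.

The results are stated and motivated in \S\ref{secmain}. Linear facts are collected in \S\ref{secprelim}, the nonlocal estimates are in \S\ref{secest}, and \S\ref{secproofs} contains the proofs of the theorems.

\section{Main results}\label{secmain}
\subsection{Formulation and precise statements}
We use the notation
\[
\jb{x}:=(16^2+|x|^2)^{1/2},\qquad \ell(r):=\log\log r,\qquad L(r):=\ell(r)\log r\qquad(r\geq16),
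\]
so that $\ell\geq1$ and $L\geq2$. For a function $f$ on $\R^2$, set
\[
\|f\|_*:=\esssup_x\frac{|f(x)|}{\ell(\jb x)},\qquad \kappa(f):=\lim_{R\to\infty}\esssup_{|x|>R}\frac{|f(x)|}{\ell(\jb x)}.
\]
Let $\mathbb S$ be the space of trace-free symmetric $2\times2$ matrices, and $A^\circ$ the orthogonal projection of a matrix $A$ onto $\mathbb S$. Fix a radial $\varphi\in C_c^\infty(B_1)$ with $\varphi\geq0$ and $\int\varphi=1$. The mean velocity and mean strain of a vector-valued distribution $v$ are
\[
\U[v]:=\int\varphi\, v\,dx,\qquad \Sg[v]:=\Big(\int\varphi\,\nabla v\,dx\Big)^\circ .
\]
Constants called absolute may depend on $\varphi$.

\begin{defs}\label{defsol}
A continuous vector field $v$ on $\R^2$ is admissible if $\dv v=0$, $\|\curl v\|_*<\infty$ and $v(x)=o(|x|^2)$ as $|x|\to\infty$. A solution on $[0,T]$ is a field $u\in C([0,T]\times\R^2)$ such that each $u(t)$ is admissible, $\sup_t\|\curl u(t)\|_*<\infty$, and \eqref{vort} holds in distributions. Its gauge is the continuous path $(U(t),S(t)):=(\U[u(t)],\Sg[u(t)])$.
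\end{defs}

For such fields, \eqref{vort} is equivalent to the momentum equation in \eqref{NS} with some distribution $p$. By Lemma \ref{lemvel}, every $\omega_0$ with $\|\omega_0\|_*<\infty$ is the curl of an admissible field.

\begin{thm}\label{thm1}
There is an absolute constant $c>0$ with the following property. Let $\nu\geq0$, let $u_0$ be admissible, and put $\kappa:=\kappa(\omega_0)$. Let $(U,S):[0,T]\to\R^2\times\mathbb S$ be any continuous path starting at $(\U[u_0],\Sg[u_0])$.
\begin{enumerate}
\item There is at most one solution on $[0,T]$ with datum $u_0$ and gauge $(U,S)$.
\item If $\kappa T<c$, this solution exists, and $\kappa(\omega(t))\leq\kappa/(1-\kappa t/c)$. If $\omega_0$ is bounded, then $\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$.
\end{enumerate}
In particular, if $\omega_0$ is bounded, or more generally $o(\log\log|x|)$, then $u\mapsto(U,S)$ is a bijection from the global solutions with datum $u_0$ onto the continuous paths on $[0,\infty)$ starting at $(\U[u_0],\Sg[u_0])$.
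\end{thm}

\begin{rmk}
The condition $o(|x|^2)$ cannot be relaxed to $O(|x|^2)$. The potential flow $u=t\nabla(x_1^3-3x_1x_2^2)$ solves \eqref{NS}, starts from rest and has zero gauge.
\end{rmk}

\begin{rmk}\label{rmksym}
If $m\geq3$, a field that is equivariant under rotation by $2\pi/m$ has $\U=0$ and $\Sg=0$. Conversely, for such a datum the solution with zero gauge is equivariant, by uniqueness. Hence there is exactly one symmetric solution. For $\nu=0$ and bounded vorticity this is the result of \cite{EJ}.
\end{rmk}

The next theorem says that distant vorticity affects a bounded region essentially only through the gauge.

\begin{thm}\label{thm2}
\begin{enumerate}
\item Let $u,\tilde u$ be solutions on $[0,T]$ with the same viscosity. Let $Q$ bound $\|\omega(t)\|_*$, $\|\tilde\omega(t)\|_*$ and both gauges. There are $B,\Lambda>0$, depending only on $Q,T,\nu$, with the following property. If $\omega_0=\tilde\omega_0$ on $B_{R_0}$ and $|U-\tilde U|+|S-\tilde S|\leq R_0^{-1/2}$ on $[0,T]$, then
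\begin{equation}\label{locality}
|u(t,x)-\tilde u(t,x)|\leq B\,\frac{L(R(t))}{R(t)^{1/2}}\,\jb{x}^{3/2},\qquad \ell(R(t))=e^{-\Lambda t}\ell(R_0),
\end{equation}
provided $R(T)\geq16$. If $Q$ also bounds both vorticities in $L^\infty$, one may replace $L$ by $\log$ and take $R(t)=R_0^{\exp(-\Lambda t)}$.
\item Let $u^n$ be solutions on $[0,T]$ with viscosities $\nu_n\to\nu\geq0$ and uniformly convergent gauges. Suppose that $\omega^n_0\to\omega_0$ in distributions and $|\omega_0^n|\leq k_0\ell(\jb x)+M_0$, where $k_0,M_0\geq0$ and $k_0T<c$. Then $u^n$ converges locally uniformly to the solution with viscosity $\nu$, initial vorticity $\omega_0$ and the limiting gauge.
\end{enumerate}
\end{thm}

One may prefer to prescribe a force rather than a strain. Any solution can be brought to the form $U\equiv0$ by passing to $u(t,x+\gamma(t))-\gamma'(t)$, where $\gamma'=(\varphi*u)(t,\gamma)$. In this frame the natural force to prescribe is $\Sg[\nabla p]$, the mean trace-free Hessian of the pressure.

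\begin{thm}\label{thm3}
Let $\nu\geq0$, let $u_0$ be admissible with $\omega_0\in L^\infty$ and $\U[u_0]=0$, and let $H:[0,\infty)\to\mathbb S$ be continuous. There is exactly one global solution with datum $u_0$ such that $U\equiv0$ and $\Sg[\nabla p]=H$ as distributions in time.
\end{thm}

Finally, the restriction $\kappa T<c$ is needed.

\begin{thm}\label{thm4}
Let $\nu=0$, and consider the smooth vorticity
\begin{equation}\label{example}
\omega_0(x)=\ell(\jb x)\tanh\big(x_1e^{\jb x}\big)\tanh\big(x_2e^{\jb x}\big),
\end{equation}
for which $\kappa(\omega_0)=1$. The solution with zero gauge has a maximal existence time $T_*\in[c,6]$, and $\kappa(\omega(t))\geq c/(T_*-t)$ for $t<T_*$.
\end{thm}

\begin{rmk}
By rescaling time, the datum $\kappa\omega_0$ has lifespan $T_*/\kappa$. The breakdown is a loss of the growth bound at infinity. We make no claim about singularities on compact sets.
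\end{rmk}

\subsection{Motivation and heuristics}
This subsection only explains our choice of barriers and is not used in the proofs. Take two solutions with the same bounded initial vorticity and the same gauge. Suppose that corresponding particles at distance $r$ from the origin are at most $\Omega(t,r)$ apart. The vorticity then changes the velocity by roughly
\[
\widetilde\Omega(r)=\Omega(r)\log\frac{r}{\Omega(r)}+r\int_1^r\frac{\Omega(\eta)}{\eta^2}\,d\eta+r^2\int_r^\infty\frac{\Omega(\eta)}{\eta^3}\,d\eta .
\]
The form of the two integrals reflects the fact that velocity and strain have been fixed at the origin. They resemble the integrals by which \cite{Ibd} bounds the pressure gradient. For $\Omega$ to be preserved we need
\[
\partial_t\Omega\geq C\big(r\log r\,\partial_r\Omega+\Omega\log r+\widetilde\Omega\big).
\]
Both integrals reproduce the power $r^{3/2}$, but the logarithms are unbounded, so no fixed weighted norm can be closed by Gronwall's lemma. However, the barrier carries information only where $\Omega\lesssim r$. For the dynamically rescaled profile
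\[
\Omega(t,r)=R(t)\big(r/R(t)\big)^{3/2},
\]
this is the region $r\lesssim R(t)$, in which every logarithm is $O(\log R)$. We are led to $R'=-\Lambda R\log R$. Solutions of this equation cannot descend from infinity in finite time, and this gives uniqueness. An additional factor $\log\log R$ does not change the conclusion.

A second barrier governs existence. If $|\omega|\leq\Gamma(t,r)$, particles move with speed at most about $\Gamma\,r\log r$. In the variable $\sigma=\log\log r$ the requirement on $\Gamma$ becomes the Burgers inequality $\partial_t\Gamma\geq C\Gamma\partial_\sigma\Gamma$. Data $o(\sigma)$ admit barriers on every time interval, while the profile $\Gamma=k(t)\sigma$ leads to $k'=Ck^2$. Theorem \ref{thm4} shows that the Euler equations realize this Riccati equation.

\section{Preliminaries}\label{secprelim}
We will often use that, for $\mu\geq1$ and $r\geq16$,
\begin{equation}\label{ellprop}
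\ell(\mu r)\leq(1+\log\mu)\ell(r)\leq\mu\ell(r),\qquad \int_r^\infty\frac{\ell(\eta)}{\eta^2}\,d\eta\leq\frac{2\ell(r)}{r},\qquad L(\mu r)\leq C\mu^{1/2}L(r).
\end{equation}
The function $\jb\cdot$ is convex and $1$-Lipschitz, and $dy=\eta\,d\eta\,d\vartheta$ in the coordinates $\eta=\jb y$, $\vartheta=\arg y$.

\subsection{Linear drift-diffusion equations}\label{seclin}
Let $b\in C([0,T]\times\R^2)\cap L^\infty(0,T;W^{1,1}_{\rm loc})$ be divergence free, and suppose that
\begin{equation}\label{drift}
|b(t,x)|\leq C_1\jb xL(\jb x),\qquad |b(t,x)-b(t,x')|\leq C_1\ell(r)\,\xi\log\frac{r^2}{\xi}
\end{equation}
whenever $\jb x,\jb{x'}\leq r$ and $\xi=|x-x'|>0$. Let $\zeta=\sqrt{2\nu}\,W$, with $W$ a planar Brownian motion, and set
\[
\beta:=\max_{[0,T]}|\zeta|,\qquad \mu:=1+\beta/8 .
\]
All moments of $\mu$ are finite. When $\nu=0$ we have $\zeta=0$ and $\mu=1$, and expectations can be ignored. For each path $\zeta$, consider
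\[
X_t(a)=a+\int_0^tb(s,X_s(a))\,ds+\zeta(t).
\]
This is an ordinary differential equation for $X_t-\zeta(t)$, and Osgood's criterion gives local uniqueness. The quantity $z(t):=\jb{X_t(a)-\zeta(t)}+\beta$ satisfies
\begin{equation}\label{z}
\jb{X_t(a)}\leq z(t)\leq\mu\jb{X_t(a)},\qquad |z'|\leq C_1zL(z),\qquad \ell(z(s))\leq e^{C_1T}\ell(z(t))\quad(0\leq s,t\leq T).
\end{equation}
Thus trajectories exist on all of $[0,T]$, forward and backward. As for any divergence-free log-Lipschitz field, each $X_t$ is an area-preserving homeomorphism of $\R^2$. By \eqref{ellprop} and \eqref{z},
\begin{equation}\label{pathbound}
\|f\circ X_t^{-1}\|_*\leq e^{C_1T}\mu\,\|f\|_* .
\end{equation}

\begin{lem}\label{lemlin}
Consider functions $f$ that are continuous in time as distributions, with $\sup_t\|f(t)\|_*<\infty$.
\begin{enumerate}
\item If $\partial_tf+\dv(bf)-\nu\Delta f$ is a locally bounded nonpositive function and $f(0)\leq0$, then $f\leq0$.
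\item If $\|f_0\|_*<\infty$, the only solution of $\partial_tf+\dv(bf)=\nu\Delta f$, $f(0)=f_0$, in this class is $f(t)=\E[f_0\circ X_t^{-1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varrho_\epsilon$ be a spatial mollifier. The commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} states that $b\cdot\nabla(\varrho_\epsilon*f)-\varrho_\epsilon*\dv(bf)\to0$ in $L^1_{\rm loc}$, when $b\in L^1_tW^{1,1}_{\rm loc}$ is divergence free and $f$ is locally bounded. Mollify the inequality, multiply by $3(\varrho_\epsilon*f)_+^2$ and let $\epsilon\to0$. We find that $g:=f_+^3$ satisfies $\partial_tg+\dv(bg)\leq\nu\Delta g$ weakly, with zero initial value. Put
\[
\psi(t,x):=\exp\big(-(\log\jb x)^{q(t)}\big),\qquad q(t):=2e^{C_1t}.
\]
This function and its derivatives decay faster than any power of $|x|$, so it may be used as a test function. By \eqref{drift},
\[
|b\cdot\nabla\psi|\leq C_1q\,(\log\jb x)^q\,\ell(\jb x)\,\psi=-\partial_t\psi,
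\]
and $\Delta\psi\leq C\psi$ with $C$ depending on $C_1T$. Hence $\int g(t)\psi(t)\leq C\nu\int_0^t\int g\psi$, and $g=0$. This proves the first part, and the uniqueness in the second.

For $\phi\in C_c^\infty$, the stated formula gives $\int f(t)\phi=\int f_0(a)\,\E\,\phi(X_t(a))\,da$. It\^o's formula now shows that $f$ solves the equation. The estimate \eqref{pathbound} justifies Fubini's theorem and bounds $\|f(t)\|_*$.
\end{proof}

\subsection{A renormalized Biot--Savart kernel}
Let $K(x)=x^\perp/(2\pi|x|^2)$, where $x^\perp=(-x_2,x_1)$. Let $K_\varphi:=\varphi*K$ and $\Sigma:=(\nabla K_\varphi)^\circ$. The field $K_\varphi$ is smooth and odd, $\Sigma$ is even, and $|\nabla^jK_\varphi(y)|\leq C_j\jb y^{-1-j}$. For $|y|\geq1$ the mean value property gives $K_\varphi=K$, and therefore
\begin{equation}\label{Sigma}
\Sigma(y)=\nabla K(y)=\frac{1}{2\pi|y|^4}\begin{pmatrix}2y_1y_2&y_2^2-y_1^2\\ y_2^2-y_1^2&-2y_1y_2\end{pmatrix}.
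\end{equation}
Define
\[
G(x,y):=K(x-y)+K_\varphi(y)-\Sigma(y)x,\qquad \B f(x):=\int G(x,y)f(y)\,dy .
\]
By construction, $\U[G(\cdot,y)]=0$ and $\Sg[G(\cdot,y)]=0$ for every $y$.

If $\jb x\leq r$ and $\jb y\geq2r$, then $|y|\geq2|x|$ and $|y|\geq\jb y/2$. In this case $G(x,y)$ is the remainder in the first-order Taylor expansion of $K(x-y)$ at $x=0$, so
\begin{equation}\label{far}
|G|\leq\frac{Cr^2}{\jb y^3},\qquad |\nabla_xG|\leq\frac{Cr}{\jb y^3},\qquad|\nabla_yG|\leq\frac{Cr^2}{\jb y^4}.
\end{equation}
Near the singularity we use the identity $2\pi|K(y)-K(y')|=|y-y'|/(|y||y'|)$. With $h_\delta(y):=\min\{|y|^{-1},\delta|y|^{-2}\}$, it gives
\begin{equation}\label{near}
|K(y)-K(y')|\leq h_\delta(y)+h_\delta(y')\quad\text{if }|y-y'|\leq\delta,\qquad \int_{B_s}h_\delta=2\pi\delta\Big(1+\log\frac s\delta\Big)\quad\text{if }s\geq\delta .
\end{equation}

\section{Local Continuity Estimates}\label{secest}
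Constants in this section are absolute. The first lemma describes the velocity generated by one vorticity.

\begin{lem}\label{lemvel}
Suppose that $|f(y)|\leq k\ell(\jb y)+M$ with $k,M\geq0$, and write $\Gamma(r)=k\ell(r)+M$. With $r=\jb x$,
\begin{equation}\label{growth}
\Big|\B f(x)+\Big(\int_{\jb y\leq2r}\Sigma f\,dy\Big)x\Big|\leq C\Gamma(r)\,r,\qquad |\B f(x)|\leq C\Gamma(r)\,r\log r .
\end{equation}
If $\jb x,\jb{x'}\leq r$ and $\xi=|x-x'|>0$, then
\begin{equation}\label{loglip}
|\B f(x)-\B f(x')|\leq C\Gamma(r)\,\xi\log(r^2/\xi).
\end{equation}
The field $\B f$ is admissible, with curl $f$ and $\U[\B f]=0$, $\Sg[\B f]=0$. Every admissible field $v$ satisfies
\begin{equation}\label{decomp}
v(x)=\U[v]+\Sg[v]x+\B(\curl v)(x).
\end{equation}
If $\|f_n\|_*$ is bounded and $f_n\to f$ in distributions, then $\B f_n\to\B f$ locally uniformly.
\end{lem}

\begin{proof}
On the set $\jb y\leq2r$ we have $|f|\leq2\Gamma(r)$. Over this set, $|K(x-y)|+|K_\varphi(y)|$ has integral at most $Cr$, and $|\Sigma|$ has integral at most $C\log r$. The complement contributes at most $C\Gamma(r)r$, by \eqref{far} and \eqref{ellprop}. This proves \eqref{growth}.

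For \eqref{loglip} we split in the same way. By \eqref{near}, the set $\jb y\leq2r$ contributes at most $C\Gamma(r)\xi\,(1+\log(3r/\xi)+\log r)$. By \eqref{far}, the complement contributes at most $C\Gamma(r)\xi$. Since $r^2/\xi\geq r/2\geq8$, the estimate follows.

The terms added to $K(x-y)$ in $G$ are free of curl and divergence in $x$. Hence $\dv\B f=0$ and $\curl\B f=f$. Fubini's theorem gives the vanishing of $\U[\B f]$ and $\Sg[\B f]$. If $v$ is admissible, then $v-\B(\curl v)$ has zero curl and divergence and is $o(|x|^2)$. By Liouville's theorem it is affine, with matrix in $\mathbb S$. Applying $\U$ and $\Sg$ gives \eqref{decomp}.

Finally, $G(x,\cdot)\ell(\jb\cdot)$ is integrable, so $\B f_n\to\B f$ pointwise. By \eqref{loglip} the convergence is locally uniform.
\end{proof}

It follows that every solution $u$ satisfies \eqref{drift}, with $C_1$ depending only on a bound for $\|\omega(t)\|_*$ and the gauge. The Calder\'on--Zygmund inequality gives $u\in L^\infty(0,T;W^{1,2}_{\rm loc})$. Thus Lemma \ref{lemlin} applies with $b=u$, and
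\begin{equation}\label{rep}
u(t,x)=U(t)+S(t)x+\E\,\B(\omega_0\circ X_t^{-1})(x).
\end{equation}

The second lemma is the main estimate. It bounds the change of velocity caused by a displacement that obeys the barrier.

\begin{lem}\label{lemdisp}
Let $X,Y$ be area-preserving homeomorphisms of $\R^2$, and put $m(a):=\min\{\jb{X(a)},\jb{Y(a)}\}$. Let $\|f\circ X^{-1}\|_*\leq A$ and $\|\tilde f\circ Y^{-1}\|_*\leq A$. Let $R\geq16$ and $0<\rho\leq R$. Suppose that, for almost every $a$ with $m(a)\leq\rho$,
\begin{equation}\label{disp}
f(a)=\tilde f(a),\qquad |X(a)-Y(a)|\leq\tfrac14\,m(a)^{3/2}\rho^{-1/2}.
\end{equation}
Then, for every $x\in\R^2$,
\[
\big|\B(f\circ X^{-1})(x)-\B(\tilde f\circ Y^{-1})(x)\big|\leq CA\,L(R)\,\rho^{-1/2}\jb x^{3/2}.
\]
\end{lem}

\begin{proof}
Write $r=\jb x$. Suppose first that $r\geq\rho/8$. Then $L(r)\leq CL(R)(r/\rho)^{1/2}$; this is clear if $r\leq R$, and follows from \eqref{ellprop} if $r\geq R$. So it suffices to apply \eqref{growth} to each term separately.

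Now let $r<\rho/8$. The difference equals
\[
\int\big[G(x,X(a))f(a)-G(x,Y(a))\tilde f(a)\big]\,da .
\]
We split the labels $a$ into three sets. In each set we change variables by $y=X(a)$ or $y=Y(a)$.

\emph{Labels with $m>\rho$.} We estimate the two terms separately. By \eqref{far} and \eqref{ellprop}, they contribute at most
\[
CAr^2\int_\rho^\infty\frac{\ell(\eta)}{\eta^2}\,d\eta\leq CA\,\ell(R)\,\frac{r^2}{\rho}\leq CA\,\ell(R)\,r^{3/2}\rho^{-1/2}.
\]

For the remaining labels $f=\tilde f$. By \eqref{disp}, we have $\frac34m\leq\jb\cdot\leq\frac54m$ on the segment from $X(a)$ to $Y(a)$. In particular, $|f(a)|\leq2A\ell(R)$.

\emph{Labels with $4r<m\leq\rho$.} The last bound in \eqref{far} holds on the whole segment. The contribution is therefore at most
\[
CA\,\ell(R)\,r^2\rho^{-1/2}\int_{\jb y\geq4r}\jb y^{-4+3/2}\,dy\leq CA\,\ell(R)\,r^{3/2}\rho^{-1/2}.
\]

\emph{Labels with $m\leq4r$.} Here $\jb X,\jb Y\leq5r$. The smooth part $K_\varphi(y)-\Sigma(y)x$ of the kernel has $y$-gradient at most $Cr\jb y^{-3}$ on the segment. It contributes at most
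\[
CA\,\ell(R)\,r\rho^{-1/2}\int_{\jb y\leq5r}\jb y^{-3+3/2}\,dy\leq CA\,\ell(R)\,r^{3/2}\rho^{-1/2}.
\]
For the singular part, we have $|X-Y|\leq\delta:=2r^{3/2}\rho^{-1/2}\leq r$. Both $x-X$ and $x-Y$ lie in the closure of $B_{6r}$. By \eqref{near}, the contribution is at most $CA\,\ell(R)\,\delta\,(1+\log(6r/\delta))$. Since $6r/\delta=3(\rho/r)^{1/2}\leq R$, this is at most $CA\,L(R)\,r^{3/2}\rho^{-1/2}$.
\end{proof}

\section{Proofs of Main Results}\label{secproofs}
All our uniqueness statements follow from the proposition in \S\ref{secbreak}. The remaining subsections prove the four theorems in order.

\subsection{The Breakthrough Scenario}\label{secbreak}
Let $u,\tilde u$ and $Q$ be as in the first part of Theorem \ref{thm2}, and set
\[
N(t):=\sup_x\frac{|u(t,x)-\tilde u(t,x)|}{\jb x^{3/2}} .
\]
Both fields are continuous and obey \eqref{drift} with a common $C_1=C_1(Q)$. Hence $N$ is finite and continuous.

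\begin{prop}\label{propbreak}
Given $A_0\geq0$, there are $B,\Lambda>0$, depending only on $Q,T,\nu,A_0$, with the following property. Let $R$ solve
\begin{equation}\label{Rode}
R'=-\Lambda\,R\,L(R),\qquad R(0)=R_0,
\end{equation}
and assume $R(T)\geq16$. Suppose that $\omega_0=\tilde\omega_0$ on $B_{R_0}$ and that
\begin{equation}\label{gaugediff}
|U(t)-\tilde U(t)|+|S(t)-\tilde S(t)|\leq R_0^{-1/2}+A_0\int_0^tN(s)\,ds\qquad(0\leq t\leq T).
\end{equation}
Then, on $[0,T]$,
\begin{equation}\label{Nbound}
N(t)<B\,L(R(t))\,R(t)^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
We will choose $B$ at the end, and we set $\Lambda:=(8+2A_0)B+14C_1$. Suppose that \eqref{Nbound} fails, and let $\tau\in[0,T]$ be the first time at which it does. If $\tau>0$, then \eqref{Nbound} holds on $[0,\tau]$ with a weak inequality. Let $X_t$ and $Y_t$ be the flows of $u$ and $\tilde u$, driven by the same path $\zeta$. We fix this path for now.

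\emph{Step 1: the particles obey the barrier.} Fix a label $a$, let $z(t)$ be the quantity in \eqref{z} for the trajectory $X_t(a)$, and assume that $z(\tau)\leq R(\tau)$. Since $\Lambda\geq C_1$, a backward comparison of \eqref{z} with \eqref{Rode} gives $z\leq R$ on $[0,\tau]$. In particular, $a\in B_{R_0}$. We claim that
\begin{equation}\label{theta}
|X_t(a)-Y_t(a)|<\Omega(t):=\tfrac14\,z(t)^{3/2}R(t)^{-1/2}\qquad(0\leq t\leq\tau).
\end{equation}
This is true at $t=0$. The noise cancels in $X_t-Y_t$, so this difference is $C^1$ in time.

Suppose that equality occurs for the first time at some $t\in(0,\tau]$. At that time $16R^{-1/2}\leq\Omega\leq R/4$, and $\jb{X_t},\jb{Y_t}\leq2R$. We use the weak form of \eqref{Nbound}, and \eqref{drift} with $r=2R$, to get
\begin{align*}
\frac{d}{dt}|X_t-Y_t|&\leq|u(t,X_t)-\tilde u(t,X_t)|+|\tilde u(t,X_t)-\tilde u(t,Y_t)|\\
&\leq4BL(R)\,\Omega+C_1\ell(2R)\,\Omega\log\frac{4R^2}{\Omega}\leq(4B+5C_1)L(R)\,\Omega .
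\end{align*}
On the other hand,
\[
\Omega'=\Big(\frac{3z'}{2z}-\frac{R'}{2R}\Big)\Omega\geq\frac{\Lambda-3C_1}{2}\,L(R)\,\Omega>(4B+5C_1)L(R)\,\Omega .
\]
This is impossible at a first contact, and \eqref{theta} follows. The same argument applies with $X$ and $Y$ exchanged.

\emph{Step 2: the velocity obeys a better bound.} Put $\rho:=R(\tau)/\mu^3$. Take a label with $m:=\min\{\jb{X_\tau(a)},\jb{Y_\tau(a)}\}\leq\rho$. By symmetry we may assume $m=\jb{X_\tau(a)}$. Then $z(\tau)\leq\mu m\leq R(\tau)$, so Step 1 gives $a\in B_{R_0}$ and
\[
|X_\tau(a)-Y_\tau(a)|\leq\tfrac14(\mu m)^{3/2}R(\tau)^{-1/2}=\tfrac14m^{3/2}\rho^{-1/2}.
\]
Thus Lemma \ref{lemdisp} applies to $f=\omega_0$ and $\tilde f=\tilde\omega_0$, with $A=e^{C_1T}\mu Q$ by \eqref{pathbound}. Taking expectations in \eqref{rep}, we obtain
\[
|\B\omega(\tau)-\B\tilde\omega(\tau)|(x)\leq C_2\,L(R(\tau))R(\tau)^{-1/2}\jb x^{3/2},\qquad C_2:=Ce^{C_1T}Q\,\E\,\mu^{5/2}.
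\]
The constant $C_2$ does not depend on $B$ or $\Lambda$.

It remains to add the affine part. By \eqref{Rode}, we have $(R^{-1/2})'=\frac\Lambda2L(R)R^{-1/2}$. Hence the right side of \eqref{gaugediff} at time $\tau$ is at most
\[
R_0^{-1/2}+\frac{2A_0B}{\Lambda}R(\tau)^{-1/2}\leq2R(\tau)^{-1/2}\leq L(R(\tau))R(\tau)^{-1/2}.
\]
Therefore $N(\tau)\leq(C_2+1)L(R(\tau))R(\tau)^{-1/2}$. With $B:=C_2+2$, this contradicts the definition of $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{secpf1}
\subsubsection{Uniqueness}
The solution of \eqref{Rode} is given by $\ell(R(t))=e^{-\Lambda t}\ell(R_0)$, so $R(T)\to\infty$ as $R_0\to\infty$. Two solutions with the same datum and gauge satisfy the hypotheses of Proposition \ref{propbreak} for every large $R_0$, with $A_0=0$. Letting $R_0\to\infty$ in \eqref{Nbound} gives $N\equiv0$.

\subsubsection{Existence}
Let $P:=\max_{[0,T]}(|U|+|S|)$. We look for a barrier of the form $\Gamma(t,x)=k(t)\ell(\jb x)+M(t)$. Suppose that
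\begin{equation}\label{bform}
b(t,x)=U(t)+S(t)x+\B f(t)(x),\qquad |f(t,x)|\leq\Gamma(t,x).
\end{equation}
Then $|b|\leq C(\Gamma+P)\jb x\log\jb x$ by \eqref{growth}. We also have $|\nabla\Gamma|\leq k/(\jb x\log\jb x)$ and $|\Delta\Gamma|\leq Ck$. Hence
\[
|b\cdot\nabla\Gamma|+\nu|\Delta\Gamma|\leq C_0k\,(k\ell(\jb x)+M+P+\nu)
\]
with $C_0$ absolute. It follows that $\partial_t\Gamma+b\cdot\nabla\Gamma-\nu\Delta\Gamma\geq0$ if
\begin{equation}\label{kM}
k'=C_0k^2,\qquad M'=C_0k\,(M+P+\nu).
\end{equation}
Set $c:=1/C_0$. Since $\kappa T<c$, we can choose $k_0,M_0\geq0$ with $k_0T<c$ and $|\omega_0|\leq k_0\ell(\jb x)+M_0$. Any $k_0>\kappa$ close to $\kappa$ will do. The solution of \eqref{kM} with these initial values exists on $[0,T]$, is nondecreasing, and has $k(t)=k_0/(1-k_0t/c)$.

We construct approximations with a time delay. Let $\omega^n$ solve
\begin{equation}\label{delay}
\partial_t\omega^n+\dv(b^n\omega^n)=\nu\Delta\omega^n,\qquad\omega^n(0)=\omega_0,\qquad b^n(t)=U(t)+S(t)x+\B\omega^n\big((t-\tfrac1n)_+\big).
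\end{equation}
Suppose that $\omega^n$ is known on $[0,j/n]$ and obeys $|\omega^n|\leq\Gamma$ there. Then $b^n$ is known up to time $\min\{T,(j+1)/n\}$. It has the form \eqref{bform}, because $\Gamma$ is nondecreasing in time. By Lemma \ref{lemvel} it is continuous and satisfies the assumptions of \S\ref{seclin}. Lemma \ref{lemlin} extends $\omega^n$ to this interval, and its first part, applied to $\pm\omega^n-\Gamma$, gives $|\omega^n|\leq\Gamma$. By induction, $\omega^n$ exists on $[0,T]$ and obeys this bound.

For each $\phi\in C_c^\infty$, the functions $t\mapsto\int\omega^n(t)\phi$ are Lipschitz uniformly in $n$. After passing to a subsequence, there is an $\omega$ with $|\omega|\leq\Gamma$ such that $\omega^n(t_n)\to\omega(t)$ in distributions whenever $t_n\to t$. By Lemma \ref{lemvel}, $b^n$ converges locally uniformly on $[0,T]\times\R^2$ to
\[
u:=U+Sx+\B\omega .
\]
We may therefore pass to the limit in \eqref{delay}. The field $u$ is a solution with gauge $(U,S)$, and $u(0)=u_0$ by \eqref{decomp}.

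By uniqueness, $u$ does not depend on the choice of $k_0$ and $M_0$. Letting $k_0\downarrow\kappa$ gives the bound on $\kappa(\omega(t))$. If $\omega_0$ is bounded, we take $k_0=0$ and $M_0=\|\omega_0\|_{L^\infty}$. If $\kappa=0$, then $T$ is arbitrary, and uniqueness allows us to combine the solutions into a global one. \qed

\subsection{Proof of Theorem \ref{thm2}}
Estimate \eqref{locality} is Proposition \ref{propbreak} with $A_0=0$. When both vorticities are bounded, Lemma \ref{lemvel} with $k=0$ gives \eqref{drift} with $\ell$ replaced by $1$ and $L$ by $\log$. Moreover, composition with $X_t^{-1}$ preserves the $L^\infty$ norm. The proofs of Lemma \ref{lemdisp} and Proposition \ref{propbreak} then hold unchanged with this replacement, and \eqref{Rode} has the solution $R_0^{\exp(-\Lambda t)}$.

For the second part, each $u^n$ is by uniqueness the solution constructed in \S\ref{secpf1}. Hence $|\omega^n|\leq\Gamma$, where $\Gamma$ is obtained from \eqref{kM} using upper bounds for the viscosities and the gauges. The compactness argument of \S\ref{secpf1} applies to every subsequence. Each limit is a solution with the stated viscosity, initial vorticity and gauge. There is only one such solution, so the whole sequence converges. \qed

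\subsection{Proof of Theorem \ref{thm3}}
Apply $\Sg$ to the momentum equation. For any solution, the condition $\Sg[\nabla p]=H$ is equivalent to
\begin{equation}\label{Sode}
S'=-H+\Sg[\nu\Delta u-\dv(u\otimes u)].
\end{equation}
After integrating by parts, the last term is a quadratic function of the restriction of $u$ to $B_1$, and it is locally Lipschitz for the supremum norm. Two solutions with $U\equiv0$ and the same $u_0$ and $H$ therefore satisfy $|S(t)-\tilde S(t)|\leq A_0\int_0^tN$ on $[0,T]$, for some $A_0$. Proposition \ref{propbreak} with $R_0\to\infty$ shows that they coincide.

For existence, write $u=Sx+v$ with $v=\B\omega$. A matrix $S\in\mathbb S$ has $S^2=-(\det S)I$. Thus $\dv(Sx\otimes Sx)=-(\det S)x$, and $\Sg$ annihilates this field. The term quadratic in $S$ drops out, and \eqref{Sode} reads
\[
S'=-H+F(S,v),\qquad F(S,v):=\Sg\big[\nu\Delta v-\dv(v\otimes v+v\otimes Sx+Sx\otimes v)\big].
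\]
The function $F$ is affine in $S$. With $\|v\|=\sup_{B_1}|v|$, it satisfies $|F(S,v)|\leq C\|v\|(\nu+\|v\|+|S|)$.

Now run the scheme \eqref{delay} with $U=0$ and with $S$ replaced by the solution $S^n$ of the linear equation
\[
(S^n)'=-H+F(S^n,v^n),\qquad S^n(0)=\Sg[u_0],\qquad v^n(t):=\B\omega^n\big((t-\tfrac1n)_+\big).
\]
Lemma \ref{lemlin} gives $\|\omega^n(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$, so $\|v^n\|\leq C\|\omega_0\|_{L^\infty}$. By Gronwall's lemma, $S^n$ is bounded in $C^1([0,T])$ for every $T$. We pass to the limit as in \S\ref{secpf1}, along a subsequence on which $S^n$ converges uniformly. The limit is a solution on $[0,T]$ with $U\equiv0$ that satisfies \eqref{Sode}. Since $T$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm4}}
Let $u$ be a solution on $[0,T]$ with $\nu=0$, zero gauge and initial vorticity \eqref{example}. Put $Q:=\sup_t\|\omega(t)\|_*$, and let $C_1$ be the constant in \eqref{drift}. We will show that $T<6$. The constants below may depend on $u$, and all error terms are uniform in $t\in[0,T]$.

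By uniqueness, $u$ is equivariant under reflection in both axes. Hence the axes and the quadrants are invariant under the flow. The vorticity $\omega(t)=\omega_0\circ X_t^{-1}$ is odd in each variable and has the sign of $x_1x_2$. With $r=\jb x$, formulas \eqref{growth} and \eqref{Sigma} give
\begin{equation}\label{hyper}
u(t,x)=I(t,r)\,(-x_1,x_2)+O(r\ell(r)),\qquad I(t,r):=\frac1\pi\int_{|y|\geq1,\ \jb y\leq2r}\frac{y_1y_2}{|y|^4}\,\omega(t,y)\,dy .
\end{equation}
The integrand is nonnegative. We follow the vorticity in the sector
\[
\mathcal C:=\{x:\ 0<x_1/2\leq x_2\leq x_1\}.
\]

\subsubsection{The vorticity carried into the sector}
Let $x\in\mathcal C$ be large and let $a=X_t^{-1}(x)$. By \eqref{z},
\begin{equation}\label{alarge}
\ell(\jb a)\geq e^{-C_1T}\ell(\jb x).
\end{equation}
Also by \eqref{z}, the trajectory satisfies $\jb{X_s(a)}\leq\bar r$, where $\log\bar r:=(\log\jb a)^{\exp(C_1T)}$.

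Let $\xi(s)>0$ be its $j$th coordinate, $j\in\{1,2\}$. Since $u_j$ vanishes on $\{x_j=0\}$, estimate \eqref{drift} gives $|\xi'|\leq C_1\ell(\bar r)\,\xi\log(\bar r^2/\xi)$. Thus $\log(\bar r^2/\xi)$ changes on $[0,T]$ by a factor of at most $(\log\bar r)^{C_1T}$. As $\xi(t)=x_j\geq1$, we obtain
\[
\log(1/a_j)\leq2(\log\bar r)^{1+C_1T}=o(\jb a).
\]
Both hyperbolic tangents in \eqref{example} therefore tend to $1$ at the point $a$, and
\begin{equation}\label{carried}
\omega(t,x)=(1+o(1))\,\ell(\jb a)\qquad(x\in\mathcal C,\ |x|\to\infty).
\end{equation}

\subsubsection{The Riccati iteration}
Call a continuous function $k:[0,T]\to(0,\infty)$ a lower profile if
\[
\omega(t,x)\geq(k(t)-o(1))\,\ell(\jb x)\qquad(x\in\mathcal C,\ |x|\to\infty).
\]
Every lower profile is at most $Q$. By \eqref{alarge} and \eqref{carried}, the constant $k_0:=e^{-C_1T}$ is one. We claim that if $k$ is a lower profile, then so is $\exp(\frac16\int_0^tk)$.

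Restrict the integral in \eqref{hyper} to $\mathcal C$ and its three reflections. We have
\[
\frac4\pi\int_{\arctan(1/2)}^{\pi/4}\sin\vartheta\cos\vartheta\,d\vartheta=\frac{3}{5\pi}>\frac16,\qquad\int_{16}^r\frac{\ell(\eta)}{\eta}\,d\eta=(1+o(1))L(r).
\]
Hence $I(t,r)\geq(\frac{3}{5\pi}k(t)-o(1))L(r)$. The error in \eqref{hyper} is smaller than this main term by a factor of order $\log r$. So there is an $r_0\geq16$ such that, in the wedge $\mathcal W:=\{0<x_2\leq x_1,\ x_1\geq r_0\}$,
\[
u_1(t,x)\leq-\tfrac16k(t)\,x_1L(x_1),\qquad\text{and}\qquad u_2(t,x)>u_1(t,x)\ \text{ when }x_1=x_2 .
\]
These inequalities and the invariance of the axis show that $\mathcal W$ is invariant under the backward flow.

Take $x\in\mathcal C\cap\mathcal W$ and $a=X_t^{-1}(x)$. The first coordinate $\xi(s)$ of the trajectory satisfies $\frac{d}{ds}\ell(\xi)\leq-\frac16k(s)\ell(\xi)$ on $[0,t]$. Therefore
\[
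\ell(\jb a)\geq\ell(a_1)\geq\exp\Big(\frac16\int_0^tk\Big)\,\ell(x_1).
\]
Since $\ell(x_1)/\ell(\jb x)\to1$ in $\mathcal C$, the claim follows from \eqref{carried}.

Define $k_{n+1}(t):=\exp(\frac16\int_0^tk_n)$. We have $k_1\geq1\geq k_0$, so the sequence increases. All its terms are lower profiles, so it is bounded by $Q$. Its limit satisfies $k=\exp(\frac16\int_0^tk)$ on $[0,T]$. This forces $k(t)=(1-t/6)^{-1}$ and $T<6$.

Thus $T_*\leq6$, while $T_*\geq c$ by Theorem \ref{thm1}. If we had $(T_*-t)\,\kappa(\omega(t))<c$ for some $t<T_*$, then Theorem \ref{thm1}, applied from time $t$, would continue the solution beyond $T_*$. This proves the remaining assertion. \qed

\begin{thebibliography}{99}
\bibitem{BC} H. Bahouri and J.-Y. Chemin. \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides. \emph{Arch. Rational Mech. Anal.} 127 (1994).
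\bibitem{BMP} D. Benedetto, C. Marchioro and M. Pulvirenti. On the Euler flow in $\R^2$. \emph{Arch. Rational Mech. Anal.} 123 (1993).
\bibitem{CW} D. Chae and J. Wolf. The Euler equations in a critical case of the generalized Campanato space. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021).
\bibitem{CoK} D. Cobb and H. Koch. Unbounded Yudovich solutions of the Euler equations. arXiv:2410.05054.
\bibitem{CK} E. Cozzi and J. P. Kelliher. Well-posedness of the 2D Euler equations when velocity grows at infinity. arXiv:1709.07422.
\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong. Symmetries and critical phenomena in fluids. \emph{Comm. Pure Appl. Math.} 73 (2020). arXiv:1610.09701.
\bibitem{EMS} T. M. Elgindi, R. W. Murray and A. R. Said. Wellposedness and singularity formation beyond the Yudovich class. Preprint, 2023.
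\bibitem{GMS} Y. Giga, S. Matsui and O. Sawada. Global existence of two-dimensional Navier--Stokes flow with nondecaying initial velocity. \emph{J. Math. Fluid Mech.} 3 (2001).
\bibitem{HS} M. Hieber and O. Sawada. The Navier--Stokes equations in $\R^n$ with linearly growing initial data. \emph{Arch. Rational Mech. Anal.} 175 (2005).
\bibitem{Ibd} H. Ibdah. Lipschitz continuity of solutions to drift-diffusion equations in the presence of nonlocal terms. arXiv preprint, June 2020.
\bibitem{Kel} J. P. Kelliher. A characterization at infinity of bounded vorticity, bounded velocity solutions to the 2D Euler equations. \emph{Indiana Univ. Math. J.} 64 (2015).
\bibitem{Kis} A. Kiselev. Nonlocal maximum principles for active scalars. \emph{Adv. Math.} 227 (2011).
\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg. Global well-posedness for the critical 2D dissipative quasi-geostrophic equation. \emph{Invent. Math.} 167 (2007).
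\bibitem{KS} A. Kiselev and V. \v{S}ver\'ak. Small scale creation for solutions of the incompressible two-dimensional Euler equation. \emph{Ann. of Math.} 180 (2014).
\bibitem{MP} C. Marchioro and M. Pulvirenti. \emph{Mathematical Theory of Incompressible Nonviscous Fluids}. Springer, 1994.
\bibitem{Ser} P. Serfati. Solutions $C^\infty$ en temps, $n$-log Lipschitz born\'ees en espace et \'equation d'Euler. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 320 (1995).
\bibitem{Yud} V. I. Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{USSR Comput. Math. Math. Phys.} 3 (1963).
\end{thebibliography}
\end{document}
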